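# Carleson measures and complete Pick spaces: a dimension-free embedding theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Carleson measures of the Drury–Arveson space $H^2_d$ in every dimension $d=1,2,\dots,\infty$, with constants independent of $d$. Up to an absolute factor, the norm of the adjoint embedding is attained on indicator functions of balls, and also on kernel functions. Since $H^2_\infty$ is universal, this gives one geometric description of the Carleson measures of all complete Pick spaces. The theorem holds for every positive power of the Drury–Arveson kernel. The ball of Hilbert space has no doubling property, so the usual dyadic methods are replaced by a martingale built from noisy observations of a point.

**Contents**

Introduction

*Part I: Function theory*

1. Energy
2. Balls and the growth of measures
3. Monotonicity of the energy

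*Part II: Operator theory*

4. The embedding theorem
5. Various applications

Appendix: Kernel estimates

References

## Introduction

The subject of this paper is the inequality
$$
\int_B|f|^2\,d\mu\le C\|f\|^2,\qquad f\in H^2 .
$$
Here $B$ is the open unit ball of a complex Hilbert space of dimension $d$, and $H^2$ is the space with reproducing kernel $k(x,y)=(1-\langle x,y\rangle)^{-1}$, on which the $d$-shift acts. Arveson showed that for $d\ge2$ the norm of $H^2$ is not the $L^2$ norm of any measure, and that it dominates every contractive Hilbert seminorm on the polynomials [4, §§3, 4]. We ask exactly which $L^2$ norms it dominates. The measures in question are the *Carleson measures*, and we write $C(\mu)$ for the best constant.

The case $d=\infty$ contains all the others, and much more. By a theorem of Agler and McCarthy [1], every separable normalized complete Pick space is a restriction of $H^2_\infty$. Infinitely many variables are needed already for the classical Dirichlet space [10]. The known descriptions of Carleson measures have constants that depend on $d$, and they give no information in the limit.

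We prove that in all dimensions
$$
C(\mu)\asymp\sup_Q\frac1{\mu(Q)}\iint_{Q\times Q}\operatorname{Re}k(x,y)\,d\mu(x)\,d\mu(y),
$$
with absolute constants, where $Q$ runs over the level sets $\{y:|k(x,y)|\ge t\}$. The right side mentions nothing but the kernel, and the formula holds verbatim in every normalized complete Pick space (Corollary 5.1).

There is a second form of the answer. Let $T_\mu$ be the positive operator on $H^2$ whose quadratic form is $\int|f|^2d\mu$, and let $k_x=k(\cdot,x)$. For $d\geq2$ the quotients $\langle T_\mu k_x,k_x\rangle/\|k_x\|^2$ do not control $\|T_\mu\|$ [3]. We show that the next quotients of the power method do:
$$
\|T_\mu\|\asymp\sup_{x\in B}\frac{\|T_\mu k_x\|^2}{\langle T_\mu k_x,k_x\rangle}.
$$
Theorem 4.2 gives both formulas for all the kernels $(1-\langle x,y\rangle)^{-\alpha}$, $\alpha>0$, with constants depending only on $\alpha$.

Part I shows that multiplying a measure by a bounded function cannot increase its energy by much, provided the measure obeys a growth condition (Theorem 3.1). For $\alpha\le1$ this is obvious. For $\alpha>1$ the real part of the kernel changes sign, and it is the main step. Part II passes from bounded functions to square integrable ones. Section 5 treats complete Pick spaces, interpolating sequences, multipliers of weighted Dirichlet spaces, and capacities.

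The problem begins with Carleson's theorem for the disk [6] and the work of Stegenga [19] and Kerman and Sawyer [12] on the Dirichlet space. Arcozzi, Rochberg and Sawyer [3] solved it for $H^2_d$ with $d$ finite. They reduced it to the real part of the kernel and pointed out the application to complete Pick spaces, up to dimensional constants. Tchoundja [20] and Volberg and Wick [22] treated Besov–Sobolev spaces in finite dimensions by $T(1)$ theorems. These are the closest predecessors of Theorem 4.2. The $T(1)$ theorems for nondoubling measures [15], [11] assume that every ball can be covered by a bounded number of balls of half the radius. That assumption fails for $d=\infty$, and we do not use these theorems.

Several ideas are borrowed. The maximal function with an enlarged ball comes from Nazarov, Treil and Volberg [14], and good-$\lambda$ arguments on selected doubling balls are found in Tolsa's book [21]. The averaging over radii in Lemma 3.2 comes from the theory of random partitions of metric spaces [5], [9], [13], which Naor and Tao applied to maximal functions [16]. The filtration in section 3 resembles Eldan's stochastic localization [8].

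## Part I: Function theory

### 1. Energy

Let $E$ be a separable complex Hilbert space with open unit ball $B$. Fix $\alpha>0$ and put $n=2\alpha$. Let $H$ be the Hilbert space of functions on $B$ with reproducing kernel
$$
k(x,y)=(1-\langle x,y\rangle)^{-\alpha}. \tag{1.1}
$$
Thus $H=H^2$ when $\alpha=1$. We write $k_y=k(\cdot,y)$ and $\hat k_y=k_y/\|k_y\|$. All measures are finite Borel measures, positive unless called complex. Finiteness is no restriction, since $1\in H$. The constants implicit in $\lesssim$ and $\asymp$ depend on $\alpha$ alone.

The potential of a complex measure $\nu$ on $B$ is the function
$$
V_\nu(z)=\int k(z,y)\,d\nu(y),\qquad z\in B. \tag{1.2}
$$

**Definition 1.3.** *The energy of $\nu$ is $I(\nu)=\|V_\nu\|^2$, taken to be $+\infty$ if $V_\nu\notin H$.*

If $\nu$ is carried by $sB$ with $s<1$, then $V_\nu$ is the Bochner integral $\int k_y\,d\nu(y)$. In general let $\nu_\rho$ be the image of $\nu$ under $y\mapsto\rho y$, where $0<\rho<1$. Then $V_{\nu_\rho}(z)=V_\nu(\rho z)$. Homogeneous functions of different degrees are orthogonal in $H$, so $I(\nu_\rho)$ increases to $I(\nu)$:
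$$
I(\nu)=\lim_{\rho\uparrow1}\iint k(\rho x,\rho y)\,d\nu(y)\,d\bar\nu(x). \tag{1.4}
$$

*Remark.* If $\alpha\le1$ then $\operatorname{Re}k>0$, and $I(\sigma)=\iint\operatorname{Re}k\,d\sigma\,d\sigma$ for positive $\sigma$. One inequality is Fatou's lemma in (1.4). For the other, restrict $\sigma$ to $sB$, let $s\uparrow1$, and use lower semicontinuity of the norm under pointwise convergence.

Let $C(\mu)\in[0,\infty]$ be the least constant such that $\int|f|^2d\mu\le C(\mu)\|f\|^2$ for all $f\in H$.

**Proposition 1.5.** *If $C(\mu)<\infty$, then $I(g\mu)\le C(\mu)\int|g|^2d\mu$ for every $g\in L^2(\mu)$.*

*Proof.* Let $J:H\to L^2(\mu)$ be the embedding. Then $(J^*g)(z)=\langle g,Jk_z\rangle=V_{g\mu}(z)$, and $\|J^*\|^2=C(\mu)$. ∎

For $z\in B$ let $\varphi_z$ be the involutive automorphism of $B$ that exchanges $0$ and $z$. Let $\mu^z$ be the image of $|\hat k_z|^2\mu$ under $\varphi_z$.

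**Proposition 1.6.** *For every bounded Borel function $h$ and every $w\in B$,*
$$
I(h\mu^z)=I\big((h\circ\varphi_z)\,\hat k_z\,\mu\big),\qquad
\int|\hat k_w|^2d\mu^z=\int|\hat k_{\varphi_z(w)}|^2d\mu .
$$

*Proof.* The identity of [17, Theorem 2.2.2] involves only three vectors, so it holds in $E$. It reads
$$
\hat k_z(x)\,k(\varphi_z(x),\varphi_z(y))\,\overline{\hat k_z(y)}=k(x,y).
$$
Hence the involution $Uf=\hat k_z\cdot(f\circ\varphi_z)$, defined on all functions on $B$, restricts to a unitary operator on $H$. By the same identity, $U$ sends the potential of $h\mu^z$ to that of $(h\circ\varphi_z)\hat k_z\mu$, and it sends $\hat k_w$ to a unimodular multiple of $\hat k_{\varphi_z(w)}$. ∎

### 2. Balls and the growth of measures

Put
$$
\delta(x,y)=|1-\langle x,y\rangle|^{1/2},\qquad Q(x,r)=\{y\in B:\delta(x,y)\le r\}.
$$
We call $Q(x,r)$ a *ball*. We have $|k|=\delta^{-n}$ and $\delta\le\sqrt2$, and $\delta$ satisfies the triangle inequality [17, Proposition 5.1.2]. Note that $\delta(x,x)>0$. Since $\delta(x,y)^2\ge1-\operatorname{Re}\langle x,y\rangle\geq 1-\|x\|$,
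$$
\|x-y\|\le\sqrt2\,\delta(x,y),\qquad \delta(x,x)\le\sqrt2\,\delta(x,y). \tag{2.1}
$$

**Lemma 2.2.** *Suppose $\delta(x,x')\le r$. Then $|\langle x-x',y\rangle|\le3r^2+2r\delta(x,y)$ for all $y\in B$. If $\delta(x,y)\ge4r$, then every point of the segment from $1-\langle x,y\rangle$ to $1-\langle x',y\rangle$ has modulus at least $\delta(x,y)^2/4$.*

*Proof.* We have
$$
|\langle x-x',y\rangle|\le|\langle x-x',x\rangle|+\|x-x'\|\,\|y-x\|,\qquad |\langle x-x',x\rangle|\le\delta(x,x')^2+\delta(x,x)^2 .
$$
The first assertion now follows from (2.1). If $\delta(x,y)\ge4r$, the resulting bound is at most $\frac{11}{16}\delta(x,y)^2$, which gives the second. ∎

**Lemma 2.3.** *Suppose $\delta(x,x)\le r\le2$, and let $z=(1-r^2/4)x$. Then*
$$
|\hat k_z(y)|^2\asymp r^{-n}\big(1+\delta(x,y)/r\big)^{-2n},\qquad y\in B.
$$

*Proof.* Write $s=r^2/4$ and $\delta=\delta(x,y)$. Then $s\le1-\|z\|^2\le6s$, and
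$$
1-\langle y,z\rangle=s+(1-s)(1-\langle y,x\rangle).
$$
The last term has nonnegative real part. So the modulus of the sum is at least $\max(s,(1-s)\delta^2)\ge(s+\delta^2)/6$, and it is at most $s+\delta^2$. Now use $|\hat k_z(y)|^2=(1-\|z\|^2)^\alpha|1-\langle y,z\rangle|^{-2\alpha}$. ∎

**Definition 2.4.** *The growth constant of a measure $\sigma$ is*
$$
\gamma(\sigma)=\sup\{r^{-n}\sigma(Q(x,r)):x\in B,\ r>0\}.
$$

If $Q(x,r)$ is nonempty, it lies in the ball with center $x$ and radius $\min(2r,2)$, to which Lemma 2.3 applies by (2.1). Therefore
$$
\gamma(\sigma)\lesssim\sup_{z\in B}\int|\hat k_z|^2d\sigma. \tag{2.5}
$$

For $j\ge0$ put
$$
r_j=2^{-j},\qquad \kappa_j(x,y)=r_j^{-n}\big(1+\delta(x,y)/r_j\big)^{-n-1}.
$$
Summing over the balls $Q(x,2^mr_j)$ gives $\int\kappa_j(x,y)\,d\sigma(y)\lesssim\gamma(\sigma)$. By Schur's test, $\kappa_j$ defines an operator of norm $\lesssim\gamma(\sigma)$ on $L^2(\sigma)$. The following decomposition is proved in the Appendix.

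**Lemma 2.6.** *There are positive semidefinite kernels $k^{(j)}$ with $k=\sum_{j\ge0}k^{(j)}$ pointwise, such that $|k^{(j)}|\lesssim\kappa_j$ and*
$$
|k^{(j)}(x,y)-k^{(j)}(x',y)|\lesssim\frac r{r_j}\,\kappa_j(x,y)\qquad\text{whenever }\delta(x,x')\le r\le r_j .
$$

### 3. Monotonicity of the energy

When $\alpha>1$, a positive measure may have small energy because of cancellation. The next result shows that the cancellation survives multiplication by a bounded function.

**Theorem 3.1.** *For every measure $\sigma$ on $B$ and every Borel function $g$ with $|g|\le1$,*
$$
I(g\sigma)\lesssim I(\sigma)+\gamma(\sigma)\,\sigma(B).
$$

*Remark.* If $\alpha\le1$, positivity of $\operatorname{Re}k$, applied to the real and imaginary parts of $g$, gives $I(g\sigma)\le4I(\sigma)$. A reader interested only in complete Pick spaces may go directly to section 4.

We first reduce to measures of finite support. The preimage of $Q(x,r)$ under $y\mapsto\rho y$ is $Q(\rho x,r)$, so $\gamma(\sigma_\rho)\le\gamma(\sigma)$. By (1.4) we may therefore assume that $\sigma$ is carried by $sB$ with $s<1$.

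Partition $sB$ into countably many Borel sets of norm diameter less than $\varepsilon<1-s$. Keep finitely many of them, carrying all but $\varepsilon$ of the mass. Move the mass of each to one of its points, and replace $g$ there by its mean over the set. Call the results $\sigma'$ and $g'$. A ball $Q(x,r)$ that meets $sB$ has $r^2>\varepsilon$, so $\sigma'(Q(x,r))\le\sigma(Q(x,\sqrt2r))$. Thus $\gamma(\sigma')\lesssim\gamma(\sigma)$. The map $y\mapsto k_y$ is bounded and Lipschitz on $sB$, so $V_{\sigma'}\to V_\sigma$ and $V_{g'\sigma'}\to V_{g\sigma}$ in norm as $\varepsilon\to0$.

Both sides of the theorem are quadratic in $\sigma$. So for the rest of this section we assume that *$\sigma$ has finite support $X$ and $\gamma(\sigma)\le1$.* All function spaces in this section are real.

For $x\in X$ let $D(x,R)=\{x\}\cup(Q(x,R)\cap X)$. For $i\ge1$ define a probability measure on $X$ by
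$$
p_i(x)=\frac2{r_i}\int_{r_i/2}^{r_i}\frac{\sigma|_{D(x,R)}}{\sigma(D(x,R))}\,dR .
$$
This is the law of an observation of $x$ with error at most $r_i$. It may vary rapidly with $x$, but only where $\sigma$ has little mass.

**Lemma 3.2.** *For $x\in X$, $t>0$ and $i\ge1$,*
$$
\int_{Q(x,t)}\|p_i(x)-p_i(y)\|_1\,d\sigma(y)\lesssim t^n\,(t/r_i)^{1/2}.
$$

*Proof.* For $t>r_i/4$ this follows from the growth condition. Assume that $t\le r_i/4$ and that $Q(x,t)$ meets $X$. Put $v(R)=\sigma(D(x,R))$.

Let $y\in Q(x,t)\cap X$ and $r_i/2\le R\le r_i$. Both $D(x,R)$ and $D(y,R)$ contain $D(x,R-t)$ and are contained in $D(x,R+t)$. So the $\ell^1$ distance between the normalized restrictions of $\sigma$ to these two sets is at most
$$
2\Big(1-\frac{v(R-t)}{v(R+t)}\Big)\le2\log v(R+t)-2\log v(R-t).
$$
On integrating in $R$, the two terms cancel except on two intervals of length $2t$. Hence
$$
\|p_i(x)-p_i(y)\|_1\le\frac{8t}{r_i}\log\frac{v(2r_i)}{v(t)} .
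$$
By (2.1), $x\in Q(x,2t)$. The growth condition therefore gives $v(2r_i)\le(2r_i)^n$ and $v(t)=b(2t)^n$ with $0<b\le1$. The integral in the lemma is at most
$$
(2t)^n\,\frac{8t}{r_i}\Big(b\log\frac1b+nb\log\frac{r_i}t\Big).
$$
Since $b\log(1/b)\le1$, the assertion follows. ∎

Let $T_j$ be the operator on $L^2(\sigma)$ with kernel $\operatorname{Re}k^{(j)}$. Then $T_j\ge0$, $\|T_j\|\lesssim1$, and for real $g$
$$
I(g\sigma)=\sum_{j\ge0}\langle T_jg,g\rangle. \tag{3.3}
$$

**Lemma 3.4.** *There are linear operators $A_0,A_1,\dots$ on $L^2(\sigma)$, each contractive in the supremum norm, such that for every $g$*
$$
\sum_j\iint\kappa_j(x,y)\,|A_jg(x)-A_jg(y)|^2\,d\sigma(x)\,d\sigma(y)\lesssim\|g\|_2^2, \tag{3.5}
$$
$$
\sum_j\|T_j^{1/2}(g-A_jg)\|_2^2\lesssim\|g\|_2^2. \tag{3.6}
$$

*Proof.* Form a measure space $\Omega$ of total mass $\sigma(X)$ carrying $X$-valued variables $\xi,Z_1,Z_2,\dots$ as follows. The variable $\xi$ has distribution $\sigma$. Given $\xi=x$, the $Z_i$ are independent with laws $p_i(x)$. For large $i$ we have $Z_i=\xi$, so $\Omega$ may be taken finite.

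Let $W:L^2(\sigma)\to L^2(\Omega)$ be the isometry $Wg=g(\xi)$. Let $\mathbb E_i$ be the conditional expectation given $Z_1,\dots,Z_i$, with $\mathbb E_0$ the projection onto the constants. Put
$$
A_i=W^*\mathbb E_iW,\qquad \Delta_i=A_i-A_{i-1}\quad(i\ge1).
$$
The $A_i$ are averaging operators, $0\le A_0\le A_1\le\cdots$, and $A_i=\mathbf 1$ for large $i$. Fix $g$ and put
$$
f_i=(\mathbb E_i-\mathbb E_{i-1})Wg,\qquad a_i=\|f_i\|_2=\|\Delta_i^{1/2}g\|_2 .
$$
Then $\sum a_i^2\le\|g\|_2^2$.

To prove (3.5), write $[h]_j^2=\iint\kappa_j|h(x)-h(y)|^2d\sigma\,d\sigma$. Regard $f_i$ as a function of $(Z_1,\dots,Z_i)$, and let $P_i(x)=p_1(x)\times\dots\times p_i(x)$. Then $\Delta_ig(x)=\int f_i\,dP_i(x)$. The function $G_i(x)=\int f_i^2\,dP_i(x)$ satisfies $\int G_i\,d\sigma=a_i^2$. The Schwarz inequality for the measure $|P_i(x)-P_i(y)|$ gives
$$
|\Delta_ig(x)-\Delta_ig(y)|^2\le\big(G_i(x)+G_i(y)\big)\sum_{l=1}^i\|p_l(x)-p_l(y)\|_1 .
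$$
By Lemma 3.2 with $t=2^mr_j$,
$$
\int\kappa_j(x,y)\,\|p_l(x)-p_l(y)\|_1\,d\sigma(y)\lesssim\sum_{m\ge0}2^{-m}(2^mr_j/r_l)^{1/2}\lesssim2^{(l-j)/2}.
$$
Using the symmetry in $x$ and $y$, we obtain $[\Delta_ig]_j^2\lesssim2^{(i-j)/2}a_i^2$. Since $A_0g$ is constant,
$$
[A_jg]_j\lesssim\sum_{i=1}^j2^{(i-j)/4}a_i .
$$
Young's inequality for convolutions now gives (3.5).

To prove (3.6), we claim that $\|\Delta_i^{1/2}T_j\|\lesssim2^{j-i}$ for $i>j$. This is clear for $i=1$. Let $i\ge2$ and $h=T_jv$. We have $\Delta_i\le\mathbf 1-A_{i-1}$, and $h(Z_{i-1})$ lies in the range of $\mathbb E_{i-1}$. Hence
$$
\|\Delta_i^{1/2}h\|_2\le\|h(\xi)-\mathbb E_{i-1}h(\xi)\|_2\le\|h(\xi)-h(Z_{i-1})\|_2 .
$$
Either $Z_{i-1}=\xi$ or $\delta(\xi,Z_{i-1})\le r_{i-1}\le r_j$. So Lemma 2.6 gives
$$
|h(\xi)-h(Z_{i-1})|\lesssim2^{j-i}\int\kappa_j(\xi,y)\,|v(y)|\,d\sigma(y),
$$
and the claim follows from Schur's test. Consequently
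$$
\|T_j^{1/2}\Delta_i^{1/2}\|^2=\|\Delta_i^{1/2}T_j\Delta_i^{1/2}\|\lesssim2^{j-i}.
$$
Since $g-A_jg=\sum_{i>j}\Delta_ig$, we get $\|T_j^{1/2}(g-A_jg)\|_2\lesssim\sum_{i>j}2^{(j-i)/2}a_i$. This implies (3.6). ∎

*Proof of Theorem 3.1.* We may assume that $g$ is real and $|g|\le1/2$. Put $u_j=A_jg$ and $v_j=(1-u_j^2)^{1/2}$. Since $|u_j|\le1/2$, we have $|v_j(x)-v_j(y)|\le|u_j(x)-u_j(y)|$. The pair $(u_j,v_j)$ takes values in the unit circle, so
$$
u_j(x)u_j(y)+v_j(x)v_j(y)=1-\tfrac12|u_j(x)-u_j(y)|^2-\tfrac12|v_j(x)-v_j(y)|^2 .
$$
Integrate this identity against $\operatorname{Re}k^{(j)}$ and discard the nonnegative term $\langle T_jv_j,v_j\rangle$. With a constant $c$ depending only on $\alpha$, we obtain
$$
\langle T_ju_j,u_j\rangle\le\langle T_j1,1\rangle+c\,[u_j]_j^2 .
$$
By (3.3) and (3.5), $\sum_j\|T_j^{1/2}u_j\|_2^2\lesssim I(\sigma)+\sigma(B)$. By (3.6) the same bound holds for $\sum_j\|T_j^{1/2}g\|_2^2=I(g\sigma)$. ∎

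## Part II: Operator theory

### 4. The embedding theorem

We test the inequality of Proposition 1.5 on two families of functions.

**Definition 4.1.** *For a nonzero measure $\mu$ on $B$ let*
$$
C_{\rm ball}(\mu)=\sup_Q\frac{I(1_Q\mu)}{\mu(Q)},\qquad
C_{\rm ker}(\mu)=\sup_{z\in B}\frac{I(k_z\mu)}{\int|k_z|^2d\mu},
$$
*where $Q$ runs over the balls of positive measure with center in the support of $\mu$.*

**Theorem 4.2.** *For every $\alpha>0$ there is a constant $c_\alpha$ such that, in every dimension $d=1,2,\dots,\infty$ and for every nonzero measure $\mu$ on $B$,*
$$
C_{\rm ball}(\mu)\le C(\mu)\le c_\alpha\,C_{\rm ball}(\mu),\qquad
C_{\rm ker}(\mu)\le C(\mu)\le c_\alpha\,C_{\rm ker}(\mu).
$$

*Remarks.* The potential of $k_z\mu$ is $T_\mu k_z$, so these are the two formulas of the introduction. No separate growth hypothesis is needed. For a measure on the closed ball, the embedding constant, computed on the span of the kernel functions, is $\sup_\rho C(\mu_\rho)$. Such measures are therefore covered by applying the theorem to their dilates.

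The lower bounds for $C(\mu)$ follow from Proposition 1.5. All three quantities are homogeneous of degree one in $\mu$. So we assume for the rest of the section that $C_{\rm ball}(\mu)\le1$ or $C_{\rm ker}(\mu)\le1$, and we prove $C(\mu)\lesssim1$. Let $X$ be the support of $\mu$. It has full measure because $E$ is separable.

**Lemma 4.3.** *We have $\gamma(\mu)\lesssim1$. Moreover, if $x\in X$, $\delta(x,x)\le r\le2$ and $|h|\le1_{Q(x,r)}$, then*
$$
I(h\mu)\lesssim\int\big(1+\delta(x,y)/r\big)^{-2n}\,d\mu(y). \tag{4.4}
$$

*Proof.* Suppose first that $C_{\rm ball}(\mu)\le1$. Choose $c\ge2$ so that $\operatorname{Re}(1+\zeta)^{-\alpha}\ge1/2$ for $|\zeta|\le1/c$. Given $Q=Q(x,r)$ with $x\in X$ and $r>0$, put $s=\min(1,cr^2)$ and $z=(1-s)x$. For $y\in Q$ we have $1-\langle z,y\rangle=s(1+\zeta)$ with $|\zeta|\le1/c$. Therefore
$$
\tfrac12s^{-\alpha}\mu(Q)\le|V_{1_Q\mu}(z)|\le I(1_Q\mu)^{1/2}\|k_z\|\le\mu(Q)^{1/2}s^{-\alpha/2},
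$$
so $\mu(Q)\le4s^\alpha\lesssim r^n$. Any ball that meets $X$ lies in a ball of twice the radius with center in $X$. Thus $\gamma(\mu)\lesssim1$. Theorem 3.1 for $\sigma=1_Q\mu$ now gives $I(h\mu)\lesssim\mu(Q)$, which implies (4.4).

Suppose next that $C_{\rm ker}(\mu)\le1$. By Proposition 1.6, for every $z\in B$,
$$
\mu^z(B)^2=|V_{\mu^z}(0)|^2\le I(\mu^z)=I(\hat k_z\mu)\le\mu^z(B).
$$
Hence $\int|\hat k_z|^2d\mu=\mu^z(B)\le1$ for all $z$. By (2.5) and Proposition 1.6, $\gamma(\mu)\lesssim1$ and $\gamma(\mu^z)\lesssim1$.

Now take $z$ as in Lemma 2.3. Then $h=(h'\circ\varphi_z)\hat k_z$ with $|h'|^2\lesssim r^n$. Theorem 3.1 for $\sigma=\mu^z$ gives
$$
I(h\mu)=I(h'\mu^z)\lesssim r^n\int|\hat k_z|^2d\mu ,
$$
and Lemma 2.3 turns this into (4.4). ∎

For $x\in X$ and $j\in\mathbb Z$ write
$$
R_j=2\cdot4^{-j},\qquad Q_j(x)=Q(x,R_j),\qquad m_j(x)=\mu(Q_j(x)).
$$
Thus $Q_j(x)=B$ for $j\le0$. Let $L(x)\ge0$ be the largest $j$ with $R_j\ge\delta(x,x)$. For $j\le L(x)$ we have $x\in Q_j(x)$ and $m_{j-1}(x)>0$. Define the Borel function
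$$
Mf(x)=\max_{0\le j\le L(x)}\frac1{m_{j-1}(x)}\int_{Q_j(x)}|f|\,d\mu .
$$

**Lemma 4.5.** *Suppose each $x$ in a set $F\subseteq X$ is given an index $0\le j(x)\le L(x)$ with $m_{j(x)}(x)>0$. Then there are countably many $x_i\in F$ such that the balls $Q_{j(x_i)}(x_i)$ are disjoint and the balls $Q_{j(x_i)-1}(x_i)$ cover $F$. Moreover, $\|Mf\|_2\lesssim\|f\|_2$ on $L^2(\mu)$.*

*Proof.* Choose a maximal disjoint family among the given balls of index $0$. Extend it to a maximal disjoint family among those of index at most $1$, and continue. The resulting family is countable because its members have positive measure. Each given ball meets a chosen ball of at least the same radius, so the triangle inequality gives the covering property.

Applying this to $F=\{Mf>t\}$ yields $\mu(Mf>t)\le\|f\|_1/t$. Since $\|Mf\|_\infty\le\|f\|_\infty$, the Marcinkiewicz theorem gives the last assertion. ∎

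Although $\mu$ need not be doubling, it has enough doubling balls. Call an index $q\in\{0,\dots,L(x)\}$ *regular for $x$* if
$$
m_j(x)\le4^{3\alpha(q-j)}m_q(x),\qquad0\le j\le q. \tag{4.6}
$$
These are the indices at which $4^{3\alpha j}m_j(x)$ equals its running maximum. The index $0$ is regular, and $m_q(x)>0$ for regular $q$.

Put $\theta_j=m_j(x)/R_j^n$, so that $\theta_j\lesssim1$ for all $j$. If $0\le j\le L(x)$ and $p$ is the last regular index not exceeding $j$, then $m_j\le4^{-3\alpha(j-p)}m_p$. Hence
$$
\theta_j\le4^{-\alpha(j-p)}\theta_p\lesssim4^{-\alpha(j-p)}. \tag{4.7}
$$
If $q\ge1$ is regular and $|h|\le1_{Q_{q-1}(x)}$, then (4.4) and (4.6) give
$$
I(h\mu)\lesssim\sum_{j=0}^q4^{-4\alpha(q-j)}m_j(x)\lesssim m_q(x). \tag{4.8}
$$

*Proof of Theorem 4.2.* Fix $\rho<1$ and define $J:H\to L^2(\mu)$ by $Jf(x)=f(\rho x)$. This operator is bounded. We have $J^*g=V_{g\mu}(\rho\,\cdot)$, so $\|J^*g\|^2\le I(g\mu)$. The operator $T=JJ^*$ has the bounded Hermitian kernel $K(x,y)=k(\rho x,\rho y)$. Let $N=\|T\|<\infty$. We will show that
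$$
\|Tg\|_4\lesssim(1+N^{1/2})\|g\|_4,\qquad g\in L^4(\mu). \tag{4.9}
$$
By duality the same bound then holds on $L^{4/3}(\mu)$, and the Riesz–Thorin theorem gives $N\lesssim1+N^{1/2}$. Thus $N\lesssim1$ uniformly in $\rho$, and Fatou's lemma gives $C(\mu)\lesssim1$.

We record two estimates for $K$. Since $|1-\rho^2\zeta|\ge|1-\zeta|/2$ for $|\zeta|\le1$, we have $|K|\lesssim\delta^{-n}$. Together with Lemma 2.2, the same inequality gives
$$
|K(x,w)-K(y,w)|\lesssim r\,\delta(x,w)^{-n-1}\qquad\text{if }\delta(x,y)\le r,\ \ \delta(x,w)\ge4r. \tag{4.10}
$$

Fix $g\in L^4(\mu)$. Put $u=Tg$, a bounded function, and $g^*=(M|g|^2)^{1/2}$. By Lemma 4.5, $\|g^*\|_4\lesssim\|g\|_4$. By the Schwarz inequality,
$$
\int_{Q_j(x)}|g|\,d\mu\le m_{j-1}(x)\,g^*(x),\qquad j\le L(x).
$$
For $x\in X$ define
$$
u_j(x)=\int_{B\setminus Q_{j-2}(x)}K(x,w)g(w)\,d\mu(w)\quad(0\le j\le L(x)),\qquad u_{L(x)+1}(x)=u(x).
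$$
For $0\le j\le L(x)$, the difference $u_{j+1}(x)-u_j(x)$ is an integral over a subset of $Q_{j-2}(x)$ on which $\delta(x,w)\gtrsim R_j$. When $j=L(x)$, this lower bound comes from (2.1). So $|u_{j+1}(x)-u_j(x)|\lesssim\theta_{j-3}\,g^*(x)$. Summing with the help of (4.7), we find
$$
|u_q(x)-u_p(x)|\lesssim g^*(x) \tag{4.11}
$$
whenever $p$ is regular and $q$ is the next regular index, or $q=L(x)+1$ if there is none.

Let $\eta=\varepsilon/(1+N^{1/2})$, where $\varepsilon>0$ is small and depends only on $\alpha$. For $\lambda>0$ consider
$$
F=\{x\in X:|u(x)|>3\lambda,\ g^*(x)\le\eta\lambda\}.
$$
Let $x\in F$. If $\varepsilon$ is small, the jumps in (4.11) are at most $\lambda$. Since $u_0(x)=0$ and $|u(x)|>3\lambda$, there is a first regular index $q=q(x)$ with $|u_q(x)|>\lambda$. It satisfies $3\le q\le L(x)$ and
$$
\lambda<|u_q(x)|\le2\lambda. \tag{4.12}
$$
We claim that, for small $\varepsilon$, the set
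$$
S=\{y\in Q_{q-1}(x):|u(y)-u_q(x)|>\lambda/2\}
$$
has measure at most $10^{-4}m_q(x)$.

Write $g=g_1+g_2$ with $g_1=g\,1_{Q_{q-2}(x)}$, so that $u_q(x)=Tg_2(x)$. For $y\in Q_{q-1}(x)$, (4.10) gives
$$
|Tg_2(y)-Tg_2(x)|\lesssim\sum_{j=0}^{q-3}R_{q-1}R_j^{-n-1}\,m_{j-1}(x)\,g^*(x)\lesssim\varepsilon\lambda .
$$
This is at most $\lambda/4$ if $\varepsilon$ is small. Next choose $h$, unimodular on $Q_{q-1}(x)$ and zero elsewhere, with $\bar h\,Tg_1\ge0$. By (4.8) and (4.6),
$$
\int_{Q_{q-1}(x)}|Tg_1|\,d\mu=\langle J^*g_1,J^*h\rangle\le N^{1/2}\|g_1\|_2\,I(h\mu)^{1/2}
\lesssim N^{1/2}\eta\lambda\,(m_{q-3}m_q)^{1/2}\lesssim\varepsilon\lambda\,m_q .
$$
On $S$ we have $|Tg_1|>\lambda/4$, so Chebyshev's inequality proves the claim.

By (4.12), $\lambda/2<|u|<3\lambda$ on $Q_{q-1}(x)\setminus S$. Therefore
$$
\mu\big(F\cap Q_{q-1}(x)\big)\le\mu(S)\le2\cdot10^{-4}\,\mu\big(Q_q(x)\cap\{|u|>\lambda/2\}\big).
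$$
Apply Lemma 4.5 with the indices $q(x)$ and sum over the chosen balls. We obtain
$$
\mu(|u|>3\lambda)\le\mu(g^*>\eta\lambda)+2\cdot10^{-4}\,\mu(|u|>\lambda/2).
$$
Integration against $4\lambda^3\,d\lambda$ gives
$$
\tfrac1{81}\|u\|_4^4\le\eta^{-4}\|g^*\|_4^4+32\cdot10^{-4}\,\|u\|_4^4 .
$$
The last term is finite and can be absorbed on the left. This proves (4.9). ∎

### 5. Various applications

We begin with complete Pick spaces. Let $\mathcal H$ be a separable Hilbert space of measurable functions on a measurable space $Y$, with a normalized complete Pick kernel $\ell$. By [1], this means that
$$
\ell(x,y)=(1-\langle b(x),b(y)\rangle)^{-1}
$$
for some map $b:Y\to B$ that vanishes at a base point. A general irreducible complete Pick kernel differs from such a kernel by a factor $a(x)\overline{a(y)}$, which can be absorbed into the measure.

**Corollary 5.1.** *There is an absolute constant $c$ with the following property. For every such $\mathcal H$ and every nonzero finite measure $\mu$ on $Y$, the squared norm of the embedding $\mathcal H\to L^2(\mu)$ lies between $A$ and $cA$, where*
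$$
A=\sup_F\frac1{\mu(F)}\iint_{F\times F}\operatorname{Re}\ell\;d\mu\,d\mu
$$
*and $F$ runs over the sets $\{y:|\ell(x,y)|\ge t\}$, $x\in Y$, $t>0$, of positive measure.*

*Proof.* Take $\alpha=1$. We may assume that $b(Y)$ spans $E$, and then $b$ is measurable. Let $\nu$ be the image of $\mu$ under $b$. The map $f\mapsto f\circ b$ is a coisometry of $H^2$ onto $\mathcal H$, so the squared norm of the embedding is $C(\nu)$. The sets $F$ are the preimages of the balls with center in $b(Y)$. Hence $A\le C(\nu)$.

A point $x$ in the support of $\nu$ is a limit of points $x_m\in b(Y)$. Put $s_m^2=r^2+\|x-x_m\|$. The balls $Q(x_m,s_m)$ contain $Q(x,r)$, and their indicator functions converge pointwise to that of $Q(x,r)$. Since $\operatorname{Re}k>0$, it follows that $C_{\rm ball}(\nu)\le A$. Now apply Theorem 4.2. ∎

*Interpolating sequences.* Aleman, Hartz, McCarthy and Richter [2] proved that a sequence $(y_i)$ is interpolating for the multipliers of $\mathcal H$ if and only if two conditions hold. The sequence must be weakly separated, and the masses $w_i=1/\ell(y_i,y_i)$ placed at the points $y_i$ must form a Carleson measure. By Corollary 5.1, the second condition is equivalent to $\sum w_i<\infty$ together with
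$$
\sum_{y_i,y_j\in F}w_iw_j\operatorname{Re}\ell(y_i,y_j)\le C\sum_{y_i\in F}w_i
$$
for all the level sets $F$ above.

*Weighted Dirichlet spaces.* Let $\omega$ be a positive superharmonic function on the disk. Shimorin [18] showed that the space with squared norm $\|f\|_{H^2(\mathbb D)}^2+\int|f'|^2\omega\,dA$ is a complete Pick space. By the product rule, $\phi$ is a multiplier exactly when $\phi$ is bounded and $|\phi'|^2\omega\,dA$ is a Carleson measure. Corollary 5.1 therefore determines the multiplier norm up to a factor independent of $\omega$.

The next result isolates what distinguishes $H^2_d$ from the Hardy space of the disk. Write $\|x\wedge y\|^2=\|x\|^2\|y\|^2-|\langle x,y\rangle|^2$.

**Corollary 5.2.** *For $\alpha=1$ and every $d\le\infty$, with absolute constants,*
$$
C(\mu)\asymp\sup_{z\in B}\int\frac{1-\|z\|^2}{|1-\langle y,z\rangle|^2}\,d\mu(y)
+\sup_Q\frac1{\mu(Q)}\iint_{Q\times Q}\frac{\|x\wedge y\|^2}{|1-\langle x,y\rangle|^2}\,d\mu(x)\,d\mu(y).
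$$

*Proof.* Let $\beta$ be the first supremum. Then $\mu(B)\le\beta\le C(\mu)$. We have
$$
2\operatorname{Re}k(x,y)=1+\frac{1-\|x\|^2\|y\|^2}{|1-\langle x,y\rangle|^2}+\frac{\|x\wedge y\|^2}{|1-\langle x,y\rangle|^2}.
$$
Since $1-\|x\|^2\|y\|^2\le(1-\|x\|^2)+(1-\|y\|^2)$, the integral of the first two terms over $Q\times Q$ lies between $0$ and $3\beta\mu(Q)$. Apply Theorem 4.2. ∎

For $d=1$ the second supremum vanishes, and we recover Carleson's theorem.

We turn to capacities. For $F\subseteq B$ put
$$
\operatorname{cap}(F)=\inf\{\|f\|^2:f\in H,\ |f|\ge1\text{ on }F\}.
$$
The next corollary is the analogue of Stegenga's theorem [19]. It shows that a weak type embedding is automatically of strong type.

**Corollary 5.3.** *Let $\alpha>0$, and let $c$ be the least constant such that $\mu(F)\le c\operatorname{cap}(F)$ for all Borel sets $F$. Then $c\le C(\mu)\le4c_\alpha c$.*

*Proof.* The first inequality is Chebyshev's. For the second, assume $c<\infty$. Then $\mu(|f|>t)\le c\|f\|^2/t^2$. Integrating in $t$ gives
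$$
\int_Q|f|\,d\mu\le2\,(c\mu(Q))^{1/2}\|f\|.
$$
The functional $f\mapsto\int_Qf\,d\mu$ is therefore bounded, and it is represented by $V_{1_Q\mu}$. Hence $C_{\rm ball}(\mu)\le4c$. ∎

For $\alpha=1$ there is also a strong type inequality for the capacity itself. Chalmoukis and Hartz [7] developed a potential theory for $H^2_d$ on the sphere, for finite $d$, which includes a weak type inequality. The proof below is independent of section 4 and rests on the contractivity of the $d$-shift.

**Theorem 5.4.** *For $\alpha=1$, every $d\le\infty$ and every $f\in H^2$,*
$$
\sum_{j\in\mathbb Z}4^j\operatorname{cap}\{|f|>2^j\}\le1024\,\|f\|^2 .
$$

*Proof.* Let $\Lambda\subset B$ be finite. Since $\operatorname{Re}k\ge1/2$, the function $2\int|f|\,d\tau-I(\tau)$ attains a maximum among the measures $\tau$ on $\Lambda$. Fix a maximizer and put $V=V_\tau$. Adding a point mass to $\tau$ shows that $\operatorname{Re}V\ge|f|$ on $\Lambda$. Scaling $\tau$ shows that $\|V\|^2=\int|f|\,d\tau$. The last integral is $\langle f,V_{g\tau}\rangle$ for a unimodular $g$, and $\|V_{g\tau}\|\le2\|V\|$. Thus $\|V\|\le2\|f\|$.

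Multiplication by $\langle\cdot,y\rangle$ is a strict contraction on $H^2$ for $y\in B$ (see [4, Proposition 2.6]; the proof does not involve the dimension). So multiplication by $k_y$ has positive real part, and the operator $M_V$ of multiplication by $V$ satisfies $\operatorname{Re}M_V\ge0$.

Let $\psi(\zeta)=\zeta/(1+\zeta)^2$. For $\operatorname{Re}\zeta\ge0$ we have $\sum_j|\psi(2^{-j}\zeta)|\le4$. By von Neumann's inequality for the half-plane, every finite sum $\sum\pm\psi(2^{-j}M_V)$ has norm at most $4$. Averaging over the signs gives
$$
\sum_j\|\psi(2^{-j}M_V)V\|^2\le16\|V\|^2\le64\|f\|^2 .
$$
Put $w_j=4V^2/(2^j+V)^2$. The last inequality says that $\sum4^j\|w_j\|^2\le1024\|f\|^2$. Moreover $|w_j|\ge1$ on $\Lambda\cap\{|f|>2^j\}$.

Finally, let $\Lambda$ increase through the finite subsets of $B$, and take a weak cluster point of $(2^jw_j)_j$ in $\ell^2(\mathbb Z,H^2)$. Weak convergence implies pointwise convergence. So the limit functions satisfy the same norm bound, and $|w_j|\ge1$ on all of $\{|f|>2^j\}$. ∎

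*Remarks.* Every element of a complete Pick space $\mathcal H$ has the form $f\circ b$ with $f\in H^2$ of the same norm. Theorem 5.4 therefore holds in $\mathcal H$ with the same constant.

For finite $d$, the multiplier norm of $H^2_d$, which is the bound in the von Neumann inequality of [4, Theorem 8.1], can be expressed through a Carleson measure [3]. That reduction uses derivatives whose order grows with $d$. The present results do not give a dimension-free description of this multiplier norm.

### Appendix: Kernel estimates

We prove Lemma 2.6. With $w=1-\langle x,y\rangle$,
$$
k(x,y)=\frac1{\Gamma(\alpha)}\int_0^\infty e^{-tw}\,t^{\alpha-1}\,dt,
$$
and each $e^{-tw}=e^{-t}e^{t\langle x,y\rangle}$ is a positive semidefinite kernel.

Choose a smooth nonincreasing function $\chi$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_0=\chi$ and $\chi_j(t)=\chi(4^{-j}t)-\chi(4^{1-j}t)$ for $j\ge1$. These functions are nonnegative and have sum $1$. Hence the kernels
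$$
k^{(j)}(x,y)=\frac1{\Gamma(\alpha)}\int_0^\infty\chi_j(t)\,e^{-tw}\,t^{\alpha-1}\,dt
$$
are positive semidefinite and have sum $k$.

For $j\ge1$ we have $k^{(j)}(x,y)=r_j^{-n}\Phi(w/r_j^2)$, where $\Phi$ is the Laplace transform of a fixed smooth function supported in $[1/4,2]$. Repeated integration by parts gives
$$
|\Phi(\zeta)|+|\Phi'(\zeta)|\lesssim(1+|\zeta|)^{-\alpha-1},\qquad\operatorname{Re}\zeta\ge0. \tag{A.1}
$$
For $j=0$ the same formula holds with another entire function in place of $\Phi$. That function satisfies (A.1) for $|\zeta|\le2$, which is all that is needed. It follows that $|k^{(j)}|\lesssim\kappa_j$.

Now suppose $\delta(x,x')\le r\le r_j$, and write $\delta=\delta(x,y)$. By Lemma 2.2, the segment from $(1-\langle x,y\rangle)/r_j^2$ to $(1-\langle x',y\rangle)/r_j^2$ has length at most $3(r/r_j)(1+\delta/r_j)$. It lies in the right half-plane, and its points $\zeta$ satisfy
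$$
1+|\zeta|\gtrsim(1+\delta/r_j)^2 .
$$
This is trivial if $\delta<4r_j$, and otherwise it follows from Lemma 2.2. Integrating $\Phi'$ along the segment and using (A.1), we obtain
$$
|k^{(j)}(x,y)-k^{(j)}(x',y)|\lesssim r_j^{-n}\,\frac r{r_j}\,(1+\delta/r_j)^{-n-1}=\frac r{r_j}\,\kappa_j(x,y).\qquad∎
$$

### References

1. J. Agler and J. E. McCarthy, *Complete Nevanlinna–Pick kernels*, J. Funct. Anal. **175** (2000), 111–124.
2. A. Aleman, M. Hartz, J. E. McCarthy and S. Richter, *Interpolating sequences in spaces with the complete Pick property*, Int. Math. Res. Not. (2019), 3832–3854.
3. N. Arcozzi, R. Rochberg and E. Sawyer, *Carleson measures for the Drury–Arveson Hardy space and other Besov–Sobolev spaces on complex balls*, Adv. Math. **218** (2008), 1107–1180.
4. W. Arveson, *Subalgebras of $C^\ast$-algebras III: Multivariable operator theory*, Acta Math. **181** (1998), 159–228.
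5. G. Calinescu, H. Karloff and Y. Rabani, *Approximation algorithms for the 0-extension problem*, SIAM J. Comput. **34** (2004/05), 358–372.
6. L. Carleson, *Interpolations by bounded analytic functions and the corona problem*, Ann. of Math. **76** (1962), 547–559.
7. N. Chalmoukis and M. Hartz, *Potential theory and boundary behavior in the Drury–Arveson space*, preprint (2024).
8. R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. **23** (2013), 532–569.
9. J. Fakcharoenphol, S. Rao and K. Talwar, *A tight bound on approximating arbitrary metrics by tree metrics*, J. Comput. System Sci. **69** (2004), 485–497.
10. M. Hartz, *Embedding dimension of the Dirichlet space*, New York J. Math. **28** (2022).
11. T. Hytönen and H. Martikainen, *Non-homogeneous $Tb$ theorem and random dyadic cubes on metric measure spaces*, J. Geom. Anal. **22** (2012), 1071–1107.
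12. R. Kerman and E. Sawyer, *Carleson measures and multipliers of Dirichlet-type spaces*, Trans. Amer. Math. Soc. **309** (1988), 87–98.
13. M. Mendel and A. Naor, *Ramsey partitions and proximity data structures*, J. Eur. Math. Soc. **9** (2007), 253–275.
14. F. Nazarov, S. Treil and A. Volberg, *Weak type estimates and Cotlar inequalities for Calderón–Zygmund operators on nonhomogeneous spaces*, Int. Math. Res. Not. (1998), 463–487.
15. F. Nazarov, S. Treil and A. Volberg, *The $Tb$-theorem on non-homogeneous spaces*, Acta Math. **190** (2003), 151–239.
16. A. Naor and T. Tao, *Random martingales and localization of maximal inequalities*, J. Funct. Anal. **259** (2010), 731–779.
17. W. Rudin, *Function theory in the unit ball of $\mathbb C^n$*, Springer, 1980.
18. S. Shimorin, *Complete Nevanlinna–Pick property of Dirichlet-type spaces*, J. Funct. Anal. **191** (2002), 276–296.
19. D. Stegenga, *Multipliers of the Dirichlet space*, Illinois J. Math. **24** (1980), 113–139.
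20. E. Tchoundja, *Carleson measures for the generalized Bergman spaces via a $T(1)$-type theorem*, Ark. Mat. **46** (2008), 377–406.
21. X. Tolsa, *Analytic capacity, the Cauchy transform, and non-homogeneous Calderón–Zygmund theory*, Birkhäuser, 2014.
22. A. Volberg and B. D. Wick, *Bergman-type singular integral operators and the characterization of Carleson measures for Besov–Sobolev spaces on the complex ball*, Amer. J. Math. **134** (2012), 949–992.
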